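\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lb}{\bar L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oi}{O(\delta^\infty)}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\PI}{\operatorname{PI}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Szeg\H o projection on convex domains]{Regularity of the Szeg\H o projection\\ on smooth convex domains in $\C^2$}
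\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^2$ be a bounded convex domain with smooth boundary. We prove that its Szeg\H o projection is bounded on $L^p(b\Omega)$ and on $W^{s,p}(b\Omega)$ for all $1<p<\infty$ and $s\ge0$. No finite type or doubling condition is imposed, and the boundary may contain analytic discs. At each frequency we dominate the projection by a positive operator of Hilbert type, which we estimate by means of a Brownian motion killed by the Levi form.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $\Omega\subset\C^2$ be a bounded convex domain with $C^\infty$ boundary $M=b\Omega$, endowed with its surface measure. The boundary values of the functions in the Hardy space of $\Omega$ form a closed subspace $H^2(M)$ of $L^2(M)$. The Szeg\H o projection is the orthogonal projection
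$$S:L^2(M)\to H^2(M).$$

If $M$ is of finite type, $S$ is a Calder\'on--Zygmund operator for a suitable quasi-metric, and so it is bounded on $L^p$ for $1<p<\infty$. That description breaks down when the Levi form vanishes to infinite order, and the $L^p$ regularity of $S$ on such domains has remained an open problem. We solve it for all smooth convex domains in $\C^2$.

\begin{theorem}\label{main}
Let $\Omega\subset\C^2$ be a bounded convex domain with $C^\infty$ boundary. For every $1<p<\infty$ there is a constant $C$ such that
$$\|Sf\|_{L^p(M)}\le C\|f\|_{L^p(M)},\qquad f\in L^2(M)\cap L^p(M).$$
\end{theorem}

\begin{theorem}\label{sob}
Under the same hypotheses, $S$ extends to a bounded operator on $W^{s,p}(M)$ for all $1<p<\infty$ and $s\ge0$.
\end{theorem}

The $L^p$-boundedness of $S$ is known on strongly pseudoconvex domains \cite{PS}, on pseudoconvex domains of finite type in $\C^2$ \cite{Ch1,NRSW}, on convex domains of finite type \cite{MS}, and on pseudoconvex domains of finite type with locally diagonalizable Levi form \cite{CD}. Strongly pseudoconvex domains with $C^2$ boundary are treated in \cite{LS}; see also \cite{WW}. Without a finite type assumption, $L^2$ Sobolev estimates on convex boundaries go back to Boas and Straube \cite{BSt}. Halfpap, Nagel and Wainger \cite{HNW} studied convex model domains of infinite type and found that the Szeg\H o kernel can be singular away from the diagonal. On some non-smooth bounded pseudoconvex domains in $\C^2$, $S$ is bounded only for $p=2$ \cite{MZ}.

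Our starting point is the work of Monguzzi and Peloso \cite{MP} on a model worm domain, whose boundary consists of four Levi flat faces. They take the Fourier transform along the symmetries of the domain and write $S$ as a superposition of multipliers. The norms of these multipliers form a kernel of Hilbert type, such as $1/(u+v)$, in the distances $u,v$ to the edge of a face. Schur's test then finishes the proof.

A general convex boundary has no symmetries and no faces, but at a fixed frequency $1/\delta$ it has approximate ones. Let $d(x)$ be the radius up to which the complex tangent line at $x$ stays within about $\delta$ of $M$. This is our distance to the edge. We dominate the part of $S$ at frequency $1/\delta$ by local averages and the positive operator
$$d^{-1}\big(-\Delta_0+\gamma\lambda/\delta\big)^{-1}d^{-1},$$
up to a small shift in the resolvent. Here $\Delta_0$ is the sub-Laplacian, $\lambda$ is the Levi form and $\gamma>0$. For a face that is a half-plane, the corresponding kernel in the transversal variable is $\min(u,v)/(uv)$, again of Hilbert type. Convexity gives the linear decay at the edge that is needed to reach every $p$.

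Other ideas are borrowed as follows. The scale $d$ is the one used by Christ \cite{Ch2} for weighted spaces in one variable. Comparing the $\bar\partial$-Laplacian with a Schr\"odinger operator through Kato's inequality is an idea of Berndtsson \cite{Be}. The microlocalization in the transversal direction follows Kohn \cite{Ko}. Lemma \ref{maxlem} passes from single-scale to multi-scale bounds in the spirit of Carbery \cite{Ca} and Seeger \cite{Se}, and its proof imitates the Davis decomposition of a martingale \cite{Da}.

Section \ref{s2} describes the geometry of $M$ and the frequency localization of the Hardy space. In Section \ref{s3} we prove Theorem \ref{main}. Section \ref{s4} contains the proof of Theorem \ref{sob} and those of five lemmas used along the way.

\section{The boundary and the Hardy space}\label{s2}

We write $\delta=\delta_k=2^{-k}$ and $\tau=1/\delta$. Implicit constants never depend on $k$, and $k$ is taken large whenever necessary. The Euclidean product in $\C^2=\R^4$ is $v\cdot v'$, the Hermitian product is $(v,v')$, and the product in $L^2(M)$ is $\la\cdot,\cdot\ra$.

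The \emph{$\ell^2$-bound} on $L^p$ of a family of operators $\{T_i\}$ is the best constant in
$$\Big\|\big(\textstyle\sum|T_if_i|^2\big)^{1/2}\Big\|_p\le C\Big\|\big(\sum|f_i|^2\big)^{1/2}\Big\|_p .$$
Such bounds interpolate, and on $L^2$ the bound is $\sup_i\|T_i\|$. Suppose that the $T_i$ are positive, that $T_i1,T_i^*1\le\beta$, and that the maximal operators of $\{T_i\}$ and $\{T_i^*\}$ have norm at most $C_q\beta$ on every $L^q$, $1<q<\infty$. Then the $\ell^2$-bound is $\lesssim\beta$ on every $L^p$, $1<p<\infty$. This follows from $|T_if|^2\le\beta T_i|f|^2$ and duality.

\subsection{A global frame}
The signed distance to $M$, negative in $\Omega$, is convex. Composing it with a suitable convex function, we obtain a smooth convex function $\rho$ on $\R^4$ that equals the signed distance near $M$ and whose derivatives of positive order are bounded. Let $H$ be its Hessian and $\nu=\operatorname{grad}\rho$. Then $H\nu=0$ on $M$. As for every convex function with Lipschitz gradient,
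\begin{equation}\label{breg}
|\nu(z')-\nu(z)|^2\lesssim\rho(z')-\rho(z)-\nu(z)\cdot(z'-z).
\end{equation}

Identify $\C^2$ with the quaternions so that the complex structure is left multiplication by $\bi$. The fields
$$T=\bi\nu,\qquad X=\bj\nu,\qquad Y=\bk\nu=\bi X$$
form an orthonormal frame on $M$. They are divergence free, because $\bi,\bj,\bk$ are skew and $H$ is symmetric. We call the span of $X,Y$ \emph{horizontal}, and put
$$\nabla=(X,Y),\quad\Delta_0=X^2+Y^2,\quad D=-iT,\quad\Lb=X+iY .$$
The kernel of $\Lb$ in $L^2(M)$ is $H^2(M)$.

For $z\in\C^2$ and a unit vector $V$, let
$$\lambda(z,V)=H(z)V\cdot V+H(z)\bi V\cdot\bi V=\Delta_\zeta\,\rho(z+\zeta V)|_{\zeta=0}.$$
The Levi form is $\lambda(x)=\lambda(x,X(x))$. A nonnegative function $h$ with bounded second derivatives satisfies Glaeser's inequality $|\operatorname{grad}h|\lesssim\sqrt h$. Hence $\sqrt{\lambda(z,V)}$ is Lipschitz in $(z,V)$. Applying the same inequality to $z\mapsto H(z)V\cdot V$, and using polarization and $H\ge0$, we get for horizontal unit vectors $V,V'$ at a point of $M$
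\begin{equation}\label{glaeser}
|HV|+|\rho'''(V,V',\cdot)|\lesssim\sqrt\lambda .
\end{equation}
In particular, $\nabla\nu$ and $\nabla^2\nu$ are $O(\sqrt\lambda)$.

Let $e_1=HX\cdot T$ and $e_2=HY\cdot T$; both are $O(\sqrt\lambda)$. Direct computation gives
\begin{equation}\label{comm}
[X,Y]=-\lambda T+e_1X+e_2Y,\quad [T,X]\cdot T=e_2,\quad[T,Y]\cdot T=-e_1 .
\end{equation}
Therefore
\begin{equation}\label{box}
\Box:=\Lb\Lb^*=-\Delta_0+\lambda D+i(e_1X+e_2Y).
\end{equation}
Also $\Delta_0|z|^2=4+O(\sqrt\lambda)$. Multiplying by $|u|^2$ and integrating by parts, we obtain
\begin{equation}\label{gap}
\|u\|_2^2\lesssim\|\nabla u\|_2^2+\|\sqrt\lambda\,u\|_2^2 .
\end{equation}

\subsection{The distance to the edge}
Set
$$m(z,V,a)=\int_{|\zeta|<a}\lambda(z+\zeta V,V)\,dA(\zeta).$$
Let $\mu(a)$ be the mean of $\rho(z+\zeta V)-\rho(z)$ over $|\zeta|=a$. Then $\mu$ is convex and $m=2\pi a\mu'(a)$. So $m/a$ is nondecreasing and $m\ge2\pi\mu$. Define $d_\delta(z,V)$ as the unique $a$ with $m(z,V,a)=\delta$. Then
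\begin{equation}\label{dprop}
d_{K\delta}\le Kd_\delta\quad(K\ge1),\qquad|d_\delta(z+\zeta V,V)-d_\delta(z,V)|\le|\zeta| .
\end{equation}
If $\delta\le1$ and $\operatorname{dist}(z,M)\le1$, then $\delta^{1/2}\lesssim d_\delta(z,V)\lesssim1$. For such $z$ and for $K\ge1$,
\begin{equation}\label{dpert}
|z-z'|+|V-V'|\le K\delta^{1/2}\quad\Longrightarrow\quad d_\delta(z,V)\lesssim K^2d_\delta(z',V').
\end{equation}
Indeed, for $a=d_\delta(z,V)$ the Lipschitz property of $\sqrt\lambda$ gives $m(z',V',a)\lesssim K^2\delta$, and \eqref{dprop} applies.

For $x\in M$ we write $d(x)=d_k(x)=d_\delta(x,X(x))$ and $\varphi_x(\zeta)=\rho(x+\zeta X(x))$. The function $\varphi_x$ is convex and nonnegative, and its mean over $|\zeta|=d(x)$ is at most $\delta$. Hence
\begin{equation}\label{phix}
\varphi_x\lesssim\delta\ \text{ on }|\zeta|\le d(x)/2,\qquad|\operatorname{grad}\varphi_x|\lesssim\delta/d(x)\ \text{ on }|\zeta|\le d(x)/4 .
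\end{equation}
For $K\ge1$ and $0<c\le1/4$, define the plates
$$\cP^{K,c}_\delta(x)=\{y\in M:\ |(y-x,\nu(x))|\le K\delta,\ |y-x|\le c\,d(x)\}.$$

\begin{lem}\label{plates}
Fix $K$ and let $\cP_\delta=\cP_\delta^{K,1/4}$. If $y\in\cP_\delta(x)$, then
\begin{equation}\label{plate}
|\nu(y)-\nu(x)|\lesssim\delta^{1/2},\quad|(\nu(y),X(x))|\lesssim\delta/d(x),\quad d(y)\approx d(x).
\end{equation}
Moreover, $f\mapsto\sup_k(\delta_kd_k(x)^2)^{-1}\int_{\cP_{\delta_k}(x)}|f|$ is bounded on $L^q$ for $1<q\le\infty$.
\end{lem}

\begin{proof}
We have $y=x+\zeta X(x)+O(\delta)$ with $|\zeta|\le d(x)/4$. The first estimate in \eqref{plate} follows from \eqref{breg}, the second from \eqref{phix}, and the third from \eqref{dprop} and \eqref{dpert}.

Suppose that $\delta\le\delta'$ and $y\in\cP_\delta(x)\cap\cP_{\delta'}(x')$. Put $d'=d_{\delta'}(x',X(x'))$; then $d(x)\lesssim d'$ by \eqref{plate}. Let $y'\in\cP_\delta(x)$. Expanding $y'-y$ in the unitary basis $\nu(x),X(x)$ and using \eqref{plate}, we find $|(y'-y,\nu(y))|\lesssim\delta$. Expanding it in the basis $\nu(y),X(y)$ then gives $|(y'-y,\nu(x'))|\lesssim\delta'$. So $\cP_\delta(x)$ lies in a box centered at $x'$ with sides comparable to $\delta',\delta',d',d'$. By convexity, the part of $M$ in this box has area $O(\delta'd'^2)$. The Vitali argument now gives weak type $(1,1)$, and the same area estimate gives the $L^\infty$ bound.
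\end{proof}

Fix $c>0$ small, and for $f\ge0$ put
$$\cA f(y)=\int_M\frac{\one_{\cP^{8,3c}_\delta(x)}(y)}{\delta\,d(x)^2}\,f(x)\,dx .$$
By \eqref{plate}, if $c$ is small enough, $y\in\cP_\delta^{8,3c}(x)$ implies $x\in\cP_\delta^{K,1/4}(y)$ for a fixed $K$. So $\cA$ and $\cA^*$ are both dominated by the maximal operator of Lemma \ref{plates}. Thus the operators $\cA$, as $k$ varies, are $\ell^2$-bounded on every $L^p$.

\subsection{Frequency localization}
We use the semiclassical calculus on $M$ with parameter $\delta$, as in \cite{Zw}. A \emph{localized operator} is a semiclassical pseudodifferential operator of order zero whose microsupport is compact and misses the zero section. Its kernel is $O(\delta^{-3}(1+|x-y|/\delta)^{-n})$ for all $n$. Hence it is $\ell^2$-bounded on every $L^p$ as $k$ varies. For operators, $\Oi$ refers to the norm on $L^2$.

For a family $u=u_\delta$ that is polynomially bounded in $L^2$, $\WF(u)\subset T^*M$ is its semiclassical wave front set. We say that $u$ is \emph{positively localized} if $u=\Psi u+\Oi$ for a localized $\Psi$ microsupported in $\{\xi_T>0\}$. Here $\xi_X,\xi_Y,\xi_T$ are the symbols of $-i\delta X$, $-i\delta Y$, $\delta D$. For $J\subset(0,\infty)$ let
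$$\Sigma_J=\{\xi_X=\xi_Y=0,\ \xi_T\in J\}.$$

We need two known results.

First, $\Lb$ has closed range in $L^2(M)$ \cite{BSh,Ko}. So for every $g\in L^2$ there is $u$ with
\begin{equation}\label{closed}
\Lb^*u=(I-S)g,\qquad\|u\|_2\lesssim\|g\|_2 .
\end{equation}
Note that then $\Box u=\Lb g$.

Second, let $\PI$ denote harmonic extension to $\Omega$, and let $\Pi_\vartheta F(x)=\PI F(x-\vartheta\delta\nu(x))$. Let $B$ be localized with principal symbol $b$. By the parametrix for the Dirichlet problem \cite[Ch.~7]{Ta}, $\Pi_\vartheta B$ and $B\Pi_\vartheta$ are localized, with principal symbol $e^{-\vartheta|\xi|}b$, uniformly for $1\le\vartheta\le3$. Also, the Dirichlet-to-Neumann operator has principal symbol $|\xi|$. On $H^2(M)$ this operator equals $D$, by the Cauchy--Riemann equations. Therefore $\WF(Sg)$ lies in the union of $\Sigma_{(0,\infty)}$ and the zero section.

The next two lemmas are proved in Section \ref{s4}.

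\begin{lem}\label{garding}
Let $u$ be positively localized. Let $w>0$ be a smooth function on $M$ with $\sup w=O(\delta^{-3})$. Assume that, for some $\kappa\ge1$ and $C_1$,
$$|T^iw|\le C_1(\kappa\delta)^{-i}w\quad(i=1,2),\qquad w\circ\exp(\delta tT)\le C_1(1+|t|)^{C_1}w\quad(t\in\R).$$
If $\kappa$ is large, depending on $C_1$ and on the localizing operator, then for some $c_1>0$
$$\Re\int w\lambda\,\bar u\,Du\ge c_1\tau\int w\lambda|u|^2-C\delta\int w|u|^2-\Oi .$$
\end{lem}

\begin{lem}\label{noprop}
Let $g$ be polynomially bounded, let $u$ satisfy \eqref{closed}, and let $J\subset(0,\infty)$ be open. If $\WF(g)$ misses $\Sigma_J$, then so do $\WF(u)$ and $\WF(Sg)$.
\end{lem}

Let $B$ be localized, and choose a compact interval $J\subset(0,\infty)$ containing the values of $|\xi|$ on its microsupport. Let $\Psi$ be localized and microlocally equal to $I$ near $\Sigma_J$. We may take $\Psi$ microsupported in $\{\xi_T>0\}$. Apply Lemma \ref{noprop} to $g=(I-\Psi^*)f$, where $f$ is any bounded family. This gives $B^*S(I-\Psi^*)=\Oi$, that is,
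\begin{equation}\label{diag}
(I-\Psi)SB=\Oi .
\end{equation}

\section{$L^p$-boundedness of the Szeg\H o projection}\label{s3}

Given $\gamma,C_0>0$, define
$$\cL_k=-\Delta_0+\gamma\tau\lambda,\qquad G_k=(\cL_k-C_0\delta^{1/8})^{-1},\qquad\cH_k=d_k^{-1}G_kd_k^{-1}.$$
By \eqref{gap}, $\cL_k$ is bounded below by a positive constant. So for large $k$ the operator $G_k=\int_0^\infty e^{C_0\delta^{1/8}t}e^{-t\cL_k}dt$ is uniformly bounded on $L^2$ and preserves positivity. Theorem \ref{main} rests on the following result.

\begin{thm}\label{AB}
{\bf (A)} Let $B,B'$ be localized. There are $\gamma,C_0>0$ and sublinear maps $f\mapsto F\ge0$ and $f'\mapsto F'\ge0$, depending on $k$ and $\ell^2$-bounded on every $L^p$, $1<p<\infty$, such that for large $k$
$$|\la B'SBf,f'\ra|\lesssim\la F,F'\ra+\la\cH_kF,F'\ra+\delta^4\|f\|_2\|f'\|_2 .$$

{\bf (B)} For all $\gamma,C_0>0$ and $1<p<\infty$ there is $k_0$ such that $\{\cH_k\}_{k\ge k_0}$ is $\ell^2$-bounded on $L^p$.
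\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
By duality we may assume $1<p<2$. Let $I=\sum_{k\ge0}\Phi_k$ be a smooth Littlewood--Paley decomposition for the Laplace--Beltrami operator of $M$. Then $\Phi_k$ is localized with parameter $\delta_k$. Finitely many terms $S\Phi_k$ are harmless, since $\Phi_k$ maps $L^p$ to $L^2$.

Choose $\Psi_k$ as in \eqref{diag} for $B=\Phi_k$. Choose wider Littlewood--Paley operators $\tilde\Phi_k$ that equal $I$ on the microsupports of $\Phi_k$ and $\Psi_k$. For smooth $f,f'$ put $f_k=\tilde\Phi_kf$ and $f_k'=\tilde\Phi_kf'$. Then $\|f_k\|_2\lesssim\delta_k^{-3/2}\|f\|_p$, and similarly for $f'_k$. Since $L^{p'}\subset L^2$, \eqref{diag} gives
$$\la Sf,f'\ra=\sum_{k\ge k_0}\la\Psi_kS\Phi_kf_k,f_k'\ra+O(\|f\|_p\|f'\|_{p'}).$$
Apply {\bf (A)} to each term. The errors are summable. By {\bf (B)} and the Cauchy--Schwarz and H\"older inequalities, the remaining terms are at most a constant times
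$$\Big\|\big(\textstyle\sum|f_k|^2\big)^{1/2}\Big\|_p\,\Big\|\big(\sum|f'_k|^2\big)^{1/2}\Big\|_{p'}\lesssim\|f\|_p\|f'\|_{p'}.\qedhere$$
\end{proof}

\subsection{Proof of (A)}
For $x,y\in M$ and a large constant $\kappa$, let
$$s(x,y)=(y-x)\cdot T(x),\qquad\chi(x,y)=\Big(1+\frac{s^2}{(\kappa\delta)^2}+\frac{|y-x|^2}{\delta^{4/3}}\Big)^{1/2}.$$
Since $T$ is Lipschitz, $\chi(x,y')\lesssim\chi(x,y)\chi(y,y')$. The function $|s|+|y-x|^{3/2}$ is a doubling quasi-metric, and its balls of radius $\delta$ have area $\approx\delta^{7/3}$. Hence the operators $\cW$ with kernel $\delta^{-7/3}\chi^{-4}$ are $\ell^2$-bounded on every $L^p$.

For a large integer $N$, define the \emph{envelope} of $u$ by
$$[u](x)=\Big(\int w(x,y)|u(y)|^2dy\Big)^{1/2},\qquad w=\delta^{-7/3}\chi^{-2N}.$$
Since $\int w(x,y)\,dx\approx1$, we have $|\la u,h\ra|\lesssim\la[u],[h]\ra$. The envelope satisfies the following form of Kato's inequality, proved in Section \ref{s4}.

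\begin{lem}\label{kato}
Let $u$ be positively localized, with $\|u\|_2=O(\delta^{-3})$. If $N$, and then $\kappa$, are chosen large enough, there are $\gamma,C_0>0$ such that
$$[u]\lesssim G_k\big([\Box u]+\delta^{20}\big).$$
The choices depend on $u$ only through the localizing operator.
\end{lem}

Normalize $\|f\|_2=\|f'\|_2=1$.

\smallskip\noindent\emph{Step 1: a local reproducing formula.}
Let $\beta_1,\beta_2$ be radial bump functions on $\C$ with integral $1$, supported in $|\zeta|<1/4$ and $|\zeta|<c$ respectively. For $x\in M$ write $z=x+\zeta_1\nu(x)+\zeta_2X(x)$, and put
$$\beta_x(z)=(\delta d(x))^{-2}\,\beta_1(2+\zeta_1/\delta)\,\beta_2(\zeta_2/d(x)).$$
On the polydisc $|\zeta_1+2\delta|<\delta/4$, $|\zeta_2|<c\,d(x)$, \eqref{breg} gives
$$\rho(z)=\varphi_x(\zeta_2)+\Re\zeta_1+O(\delta^{3/2}).$$
By \eqref{phix} and convexity, $0\le\varphi_x(\zeta_2)\le\delta/4$ there if $c$ is small. So every point of this polydisc has the form $y-\vartheta\delta\nu(y)$ with $1<\vartheta<3$ and $y\in\cP^{6,2c}_\delta(x)$.

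Let $\cM h(x)=\int\beta_x\,\PI h\,dV$. This operator has norm $O(\delta^{-3})$ on $L^2$. The mean value property gives $\cM S=\Pi_2S$.

Since $\Pi_2$ is microlocally elliptic, there are localized $C,C'$ with $B^*=C\Pi_2+\Oi$ and $B'=C'\Pi_2+\Oi$. By \eqref{diag}, choose localized $\Psi',\Psi$, microsupported in $\{\xi_T>0\}$, such that $(I-\Psi')SB$ and $(I-\Psi)S\Psi'^*$ are $\Oi$. Modulo $\Oi$,
$$B'SB=C'\cM SB=C'\cM\Psi'SB=C'\cM\Psi'S\cM^*C^*=C'\cM\Psi'S\Psi^*\cM^*C^* .$$
Thus $\la B'SBf,f'\ra=\la Sg,g'\ra+\Oi$, where
$$g=\Psi^*\cM^*C^*f,\qquad g'=\Psi'^*\cM^*C'^*f' .$$

\smallskip\noindent\emph{Step 2: pointwise bounds.}
Put $F=\cW\cA|C^*f|$ and $F'=\cW\cA|C'^*f'|$. These maps are $\ell^2$-bounded. We claim that
\begin{equation}\label{point}
|g|\lesssim F,\qquad[\Lb g]\lesssim F/d,
\end{equation}
and likewise for $g'$.

Let $\mathcal J$ be the Jacobian of the normal coordinates near $M$. Then $g=\int_1^3(\Pi_\vartheta\Psi)^*b_\vartheta\,d\vartheta$, where
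$$b_\vartheta(y)=\delta\,\mathcal J(y,\vartheta\delta)\int\beta_x\big(y-\vartheta\delta\nu(y)\big)\,C^*f(x)\,dx .$$
Differentiate $y-\vartheta\delta\nu(y)$ along $X$ or $Y$. By \eqref{plate}, the $\zeta_1$-component of the derivative is $O(\delta/d(x))$. The $\zeta_2$-component is $O(1)$. Therefore
$$|b_\vartheta(y)|+d(y)|\Lb b_\vartheta(y)|\lesssim\int\frac{\one_{\cP^{6,2c}_\delta(x)}(y)}{\delta\,d(x)^2}|C^*f(x)|\,dx\lesssim F(y).$$
For the last inequality, note that if $y\in\cP^{6,2c}_\delta(x)$, then $\cP^{8,3c}_\delta(x)$ contains all $y'$ with $|s(y,y')|\le\delta$ and $|y'-y|\le\delta^{2/3}$.

Both $(\Pi_\vartheta\Psi)^*$ and its commutator with $\Lb$ are localized operators. We also have
$$F(y)\lesssim\chi(x,y)^4F(x),\qquad d(x)\lesssim\chi(x,y)^2d(y),\qquad\chi(x,y)\lesssim1+|x-y|/\delta,$$
the second by \eqref{dpert}. Hence $|g|\lesssim F$ and $|\Lb g|\lesssim F/d$. For $N$ large the same inequalities give $[F/d]\lesssim F/d$, which proves \eqref{point}.

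\smallskip\noindent\emph{Step 3: the canonical solution.}
Let $u$ satisfy \eqref{closed}. Then
$$\la Sg,g'\ra=\la g,g'\ra-\la u,\Lb g'\ra .$$
The families $g,g'$ are microlocalized in a fixed compact set $\mathcal K\subset\{\xi_T\in J\}$, where $J\subset(0,\infty)$ is a compact interval. The operator $\Box$ is elliptic away from $\{\xi_X=\xi_Y=0\}$. Together with Lemma \ref{noprop}, this gives
$$\WF(u)\cap\{\xi_T>0\}\subset\mathcal K\cup\Sigma_J .$$
Let $\Psi_1$ be localized, microsupported in $\{\xi_T>0\}$, and microlocally equal to $I$ near $\mathcal K\cup\Sigma_J$. Then $u_1=\Psi_1u$ is positively localized, and
$$\Box u_1=\Lb g+\Oi,\qquad\la u,\Lb g'\ra=\la u_1,\Lb g'\ra+\Oi .$$
By Lemma \ref{kato} and \eqref{point},
$$|\la u_1,\Lb g'\ra|\lesssim\big\la G_k([\Lb g]+\delta^{20}),[\Lb g']\big\ra\lesssim\la\cH_kF,F'\ra+\delta^4 .$$
Since $|\la g,g'\ra|\lesssim\la F,F'\ra$, this proves {\bf (A)}.\qed

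\subsection{Proof of (B)}
Let $\zeta_t=\zeta^1_t+i\zeta^2_t$ be Brownian motion in $\C$ with generator $\Delta_\zeta$, started at $0$. Let $W_t$ be the diffusion on $M$ given by the Stratonovich equation
$$dW=X(W)\circ d\zeta^1+Y(W)\circ d\zeta^2 .$$
Its semigroup $P_t=e^{t\Delta_0}$ is symmetric and Markov. By Stein's maximal theorem \cite[Ch.~III]{St}, $\sup_t|P_tf|$ is bounded on $L^q$ for $q>1$. Hence $\{P_t\}$ is $\ell^2$-bounded. The Feynman--Kac formula reads
$$e^{-t\cL_k}f(x)=\mathbb E_x\big[e^{-\gamma\tau\Gamma_t}f(W_t)\big],\qquad\Gamma_t=\int_0^t\lambda(W_s)\,ds .$$
We use two more lemmas, whose proofs are in Section \ref{s4}. The first supplies the linear decay at the edge.

\begin{lem}\label{planar}
Let $\varphi$ be a smooth convex function on $\C$ with bounded Hessian. Put
$$m(\zeta,a)=\int_{|\zeta'-\zeta|<a}\Delta\varphi(\zeta')\,dA(\zeta'),\qquad\Gamma_t^\flat=\int_0^t\Delta\varphi(\zeta_s)\,ds .$$
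For $a,t>0$ and $K\ge1$, with absolute constants,
\begin{align}
\mathbb P\big(\Gamma_t^\flat<Km(0,a)\big)&\lesssim Ka/\sqrt t,\label{pl1}\\
\mathbb P\big(\Gamma_t^\flat<Km(\zeta_t,a),\ |\zeta_t|\le K\sqrt t\big)&\lesssim K^3a/\sqrt t .\label{pl2}
\end{align}
\end{lem}

\begin{lem}\label{maxlem}
Let $t_j=\theta4^{-j}$, $\Lambda\ge2$ and $\beta\ge1/\Lambda$. Let $R_j$ be kernel operators such that $0\le R_j\le P_{t_j'}$ for some $t_j'\le t_j$, and $R_j1,R_j^*1\le\beta$. Then, for $1<q<\infty$,
$$\big\|\sup_j|R_jP_{t_j/\Lambda^2}f|\big\|_q\le C_q\,\beta\log\Lambda\,\|f\|_q .$$
\end{lem}

Fix $\theta\in[1/4,1]$ and let $t_j=\theta4^{-j}$ for $j\ge0$. For $l\in\mathbb Z$ define
$$E_{k,j,l}=\{2^{l-1}<\sqrt{t_j}/d_k\le2^l\},\qquad T_{k,j,l}=\one_{E_{k,j,l}}\frac{\sqrt{t_j}}{d_k}\,e^{-t_j\cL_k}.$$
We shall prove that for each $1<p<\infty$ there is $\eps_p>0$ such that, uniformly in $\theta$,
\begin{equation}\label{key}
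\{T_{k,j,l}\}_{k,j}\ \text{ has $\ell^2$-bound }\lesssim2^{-\eps_p|l|}\ \text{ on }L^p .
\end{equation}
Since $T_{k,j,l}\le2^lP_{t_j}$, only large $\Lambda=2^l$ needs attention. Write $t=t_j$, $a=\sqrt t/\Lambda$ and $E=E_{k,j,l}$. Then $d_k\le2a$ on $E$. The set $E$ is empty unless $\Lambda\lesssim\delta_k^{-1/2}$, and we consider only such $k$.

\smallskip\noindent\emph{Step 1: surviving paths stay close to a complex line.}
Call a path $(W_s,\zeta_s)_{0\le s\le t'}$, with $t'\le1$, \emph{$(\delta,K)$-flat} if $\Gamma_{t'}\le K\delta$ and, for all $s\le t'$,
$$|\zeta_s|\le K\sqrt{t'},\qquad|\nu(W_s)-\nu(W_0)|+|W_s-W_0-\zeta_sX(W_0)|\le K\delta^{1/2}.$$
The time reversal of such a path is $(\delta,CK^2)$-flat, and so is any subpath of duration at least $t'/2$. For every $n$,
\begin{equation}\label{bad}
\mathbb E_x\big[e^{-\gamma\tau\Gamma_{t'}};\ \text{the path is not $(\delta,K)$-flat}\big]\lesssim_nK^{-n}.
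\end{equation}

To see this, note that the event $\Gamma_{t'}\ge K^{1/2}\delta$ contributes at most $e^{-\gamma\sqrt K}$. So we may stop the path when $\Gamma$ reaches $K^{1/2}\delta$. By \eqref{glaeser}, the martingale part of $\nu(W_s)$ has quadratic variation $O(\Gamma_s)$. The It\^o drifts of $\nu(W_s)$ and of $W_s$ are $O(\int_0^s\sqrt\lambda)=O(\Gamma_s^{1/2})$. The Burkholder--Davis--Gundy inequality therefore bounds every $L^n$ norm of $\sup_s|\nu(W_s)-\nu(W_0)|$ by $C_nK^{1/4}\delta^{1/2}$. Apply the inequality again to $\int(X(W_s)-X(W_0))\,d\zeta_s$. This gives the same bound for $\sup_s|W_s-W_0-\zeta_sX(W_0)|$. Chebyshev's inequality and the Gaussian tail of $\sup_s|\zeta_s|$ now yield \eqref{bad}.

Let $\Gamma^\flat$ be the functional of Lemma \ref{planar} for $\varphi=\varphi_{W_0}$. Since $\sqrt{\lambda(z,V)}$ is Lipschitz,
\begin{equation}\label{flat}
\Gamma^\flat_{t'}\lesssim K^2\delta\quad\text{on every $(\delta,K)$-flat path.}
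\end{equation}
If $d_k(x)\le2a$, then $\delta\le m(x,X(x),2a)$. So \eqref{bad}, \eqref{flat} and \eqref{pl1} give, for every $K\ge1$,
\begin{equation}\label{surv}
e^{-t'\cL_k}1(x)\lesssim_nK^2a/\sqrt{t'}+K^{-n}\qquad(d_k(x)\le2a,\ t'\le1).
\end{equation}

\smallskip\noindent\emph{Step 2: a gain on $L^2$.}
By \eqref{surv} there is a constant $\Lambda_0$ such that $e^{-\Lambda_0^2a^2\cL_k}1\le1/2$ on $\{d_k\le2a\}$, provided $\Lambda\ge\Lambda_0$. Apply the strong Markov property at the first visit to this set, let a time $\Lambda_0^2a^2$ elapse, and repeat. We obtain
$$\int_0^\infty e^{-s\cL_k}\one_E\,ds\le2\Lambda_0^2a^2 .$$
Let $V=t^{-1}\int_{t/2}^te^{-s\cL_k}ds$. The last inequality shows that $\one_EV$ has norm $O(\Lambda^{-2})$ on $L^1$. By \eqref{surv}, it has norm $O(\Lambda^{-3/4})$ on $L^\infty$. So its norm on $L^2$ is $O(\Lambda^{-11/8})$. By the spectral theorem, $e^{-t\cL_k}$ is the product of $V$ and an operator of norm at most $2$. Hence
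\begin{equation}\label{gain}
\|T_{k,j,l}\|_{L^2\to L^2}\lesssim\Lambda^{-3/8}.
\end{equation}

\smallskip\noindent\emph{Step 3: a majorant independent of $k$.}
Take $K=\Lambda^\eps$ with $\eps>0$ small. Since $\Lambda\lesssim\delta^{-1/2}$, every point $W_0+\zeta_sX(W_0)$ considered below is within distance $1$ of $M$. Thus \eqref{dpert} applies to it.

Consider a $(\delta_k,K)$-flat path on $[0,t]$ that starts in $E$ and satisfies $|\zeta_{a^2}|\le Ka$. By \eqref{dprop} and \eqref{dpert}, $d_k(W_{a^2})\lesssim K^3a$. Put $K_1=CK^3$, and let $\mathcal G$ be the following event for paths of duration $t'=t-2a^2$:
\begin{center}
for some $k$, the path is $(\delta_k,K_1)$-flat and $d_k(W_0)\le K_1a$.
\end{center}
The part of our path over $[a^2,t-a^2]$ belongs to $\mathcal G$. Define
$$R_jf(x)=\mathbb E_x[\one_{\mathcal G}f(W_{t'})].$$
This operator does not depend on $k$, and $R_j\le P_{t'}$. By the Markov property and \eqref{bad},
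\begin{equation}\label{major}
\one_Ee^{-t\cL_k}\le P_{a^2}R_jP_{a^2}+N_{k,j},\qquad0\le N_{k,j}\le P_t,\quad N_{k,j}1\lesssim_nK^{-n}.
\end{equation}

On $\mathcal G$ we have $\delta_k\le m(W_0,X(W_0),K_1a)$ and, by \eqref{flat}, $\Gamma^\flat_{t'}\lesssim K_1^2\delta_k$. Eliminating $\delta_k$ and using \eqref{pl1}, we get $R_j1\lesssim K^C/\Lambda$.

To estimate $R_j^*1$ we reverse time. Since $X$ and $Y$ are divergence free, the pair $(W_{t'-s},\zeta_{t'-s}-\zeta_{t'})$ has the same law as $(W_s,\zeta_s)$ when $W_0$ is distributed according to surface measure. So $R_j^*1(y)$ is at most the probability that a path from $y$ is $(\delta_k,CK_1^2)$-flat and has $d_k(W_{t'})\le K_1a$ for some $k$. For such a path $\Gamma^\flat_{t'}\lesssim K^C\delta_k$. Also, \eqref{dpert} gives
$$\delta_k\le m\big(y+\zeta_{t'}X(y),X(y),K^Ca\big).$$
Eliminating $\delta_k$ and using \eqref{pl2}, we get $R_j^*1\lesssim K^C/\Lambda$.

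Apply Lemma \ref{maxlem} to $R_j$ and to $R_j^*$. It follows that the family $\{P_{a^2}R_jP_{a^2}\}_{k,j}$ has $\ell^2$-bound $\lesssim K^C\Lambda^{-1}\log\Lambda$ on every $L^q$. The family $\{N_{k,j}\}$ has $\ell^2$-bound $O(1)$ on every $L^q$ and $O(K^{-n/2})$ on $L^2$. By interpolation, with $n$ large, its $\ell^2$-bound on any given $L^q$ is $O(\Lambda^{-1})$.

Thus \eqref{major} shows that $\{T_{k,j,l}\}_{k,j}$ has $\ell^2$-bound $O(\Lambda^{C\eps})$ on every $L^q$, for every small $\eps>0$. Interpolation with \eqref{gain} proves \eqref{key}.

\smallskip\noindent\emph{Step 4: summation.}
For $F_k\ge0$ we have
$$e^{-t_j\cL_k}(\sqrt{t_j}\,F_k/d_k)=\sum_lT_{k,j,l}^*(\one_{E_{k,j,l}}F_k).$$
For fixed $k$ and $l$, the sets $E_{k,j,l}$ are pairwise disjoint in $j$. So \eqref{key}, in its dual form, gives for every $1<p<\infty$
\begin{equation}\label{sq}
\Big\|\Big(\sum_{k,j}\big|e^{-t_j\cL_k}(\sqrt{t_j}\,F_k/d_k)\big|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_p .
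\end{equation}
Splitting the integral that defines $G_k$ at time $2$, we find
\begin{align*}
\la\cH_kF_k,F_k'\ra\lesssim{}&\int_0^1\big\la e^{-t\cL_k}(\sqrt t\,F_k/d_k),\,e^{-t\cL_k}(\sqrt t\,F'_k/d_k)\big\ra\frac{dt}t\\
&+\big\la G_ke^{-\cL_k}(F_k/d_k),\,e^{-\cL_k}(F'_k/d_k)\big\ra .
\end{align*}
The sum over $k$ of the first terms is controlled by \eqref{sq} on $L^p$ and $L^{p'}$, integrated in $\theta$.

For the second terms, observe that $\{e^{-t\cL_k}\}_k$ has $\ell^2$-bound $O(1)$ on every $L^q$, being dominated by $P_t$. By \eqref{gap}, its $\ell^2$-bound on $L^2$ is at most $e^{-ct}$. Hence its $\ell^2$-bound on $L^p$ is $O(e^{-c_pt})$, and $\{G_k\}_{k\ge k_0}$ is $\ell^2$-bounded on $L^p$ for $k_0$ large. Now \eqref{sq} with $t_j=1$ controls the second terms as well. This proves {\bf (B)}.\qed

\section{Proofs of Theorem \ref{sob} and of the lemmas}\label{s4}

\subsection{Proof of Theorem \ref{sob}}
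Apply \eqref{diag} with $B=\Phi_j$ and $\delta=2^{-j}$. If $k\le j-C$, then $\Phi_k\Psi=\Oi$, and so $\Phi_kS\Phi_j=\Oi$. Since $S$ is self-adjoint,
$$\|\Phi_kS\Phi_j\|_{L^2\to L^2}\lesssim_n2^{-n\max(j,k)}\qquad(|j-k|\ge C)$$
for all $n$. Hence $S$ is bounded on $W^{s,2}$ for every $s\ge0$. Given $s>0$ and $p\ne2$, the space $W^{s,p}$ is a complex interpolation space between some $W^{s_1,2}$ and some $L^q$ with $1<q<\infty$. Theorem \ref{main} completes the proof.\qed

\subsection{Proof of Lemma \ref{garding}}
Choose $c_2>0$ and a real $h\in C_c^\infty(\R)$ such that $h(\xi_T)^2=\xi_T-c_2$ near the microsupport of the localizing operator. Let
$$A=h(\delta D)=\int k(t)\,e^{i\delta tD}dt,$$
where $k$ is a Schwartz function and $e^{i\delta tD}$ is composition with $\exp(\delta tT)$. Restricting the integral to $|t|\le\delta^{-1/2}$ changes $A$ by $\Oi$. In flow-box coordinates for $T$ it then becomes a Fourier multiplier. Therefore $\delta Du=c_2u+A^2u+\Oi$.

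Put $v=w\lambda\ge0$. Then
$$\Re\la vA^2u,u\ra=\la vAu,Au\ra+\tfrac12\la[A,[A,v]]u,u\ra .$$
The double commutator is an integral, against $k(t)k(t')$, of translations multiplied by second differences of $v$ with steps $\delta t$ and $\delta t'$. Since $|T\lambda|\lesssim\sqrt\lambda$,
$$\delta^2|T^2v|\lesssim b:=w(\kappa^{-2}\lambda+\delta^2).$$
Moreover $b\circ\exp(\delta tT)\lesssim(1+|t|)^Cb$, with constants independent of $\kappa$. By Schur's test,
$$|\la[A,[A,v]]u,u\ra|\lesssim\int b|u|^2 .$$
Divide by $\delta$, and take $\kappa$ so large that the term with $\kappa^{-2}$ is absorbed.\qed

\subsection{Proof of Lemma \ref{noprop}}
Write $\|h\|_*^2=\|\nabla h\|_2^2+\tau\|\sqrt\lambda\,h\|_2^2+\|h\|_2^2$. By \eqref{box}, \eqref{gap} and Lemma \ref{garding} with $w=1$, every positively localized $h$ satisfies
\begin{equation}\label{coer}
\|h\|_*\lesssim\|\Lb^*h\|_2+\Oi .
\end{equation}

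A given point of $\Sigma_J$ has a neighborhood of the form $\{\xi_T\in J',\ \xi_X^2+\xi_Y^2<\eps\}$ that misses $\WF(g)$. Call a symbol \emph{adapted} if it is compactly supported in this neighborhood and depends only on $\xi_T$ near $\{\xi_X=\xi_Y=0\}$. For each adapted $a$ there is an adapted $a'$ equal to $1$ near the support of $a$. Let $A,A'$ be their quantizations.

By \eqref{comm}, the Poisson brackets of $a$ with $\xi_X$ and $\xi_Y$ are smooth combinations of $e_1,e_2,\xi_X,\xi_Y$. Hence
$$[\Lb^*,A]=B_1e_1+B_2e_2+\delta(B_3X+B_4Y+B_5)+\Oi,$$
where the $B_i$ are localized and microsupported in the support of $a$. Since $e_i=O(\sqrt\lambda)$, it follows that
\begin{equation}\label{commest}
\|[\Lb^*,A]u\|_2\lesssim\delta^{1/2}\|A'u\|_*+\Oi .
\end{equation}
The same holds with $A^*A$ in place of $A$ on the left.

Let $v=\Lb^*u=(I-S)g$ and $n(a)=\|Au\|_*+\|Av\|_2$. By \eqref{coer} and \eqref{commest},
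$$\|Au\|_*\lesssim\|Av\|_2+\delta^{1/2}n(a')+\Oi .$$
Since $A^*A\Lb v=A^*A\Lb g=\Oi$, we also have
$$\|Av\|_2^2=\la\Lb A^*Av,u\ra=\la v,[A^*A,\Lb^*]u\ra+\Oi\lesssim\delta^{1/2}n(a')^2+\Oi .$$
Thus $n(a)\lesssim\delta^{1/4}n(a')+\Oi$. All the quantities $n(a)$ are bounded by one fixed power of $1/\delta$, so iteration gives $n(a)=\Oi$. Since $Sg=g-v$, the lemma follows.\qed

\subsection{Proof of Lemma \ref{kato}}
Put $\eta=\delta^{1/8}$, $\omega=1+\tau\lambda(x)$ and
$$\Theta=\delta^{42}+[u]^2,\qquad U=\Theta^{1/2},\qquad\mathcal I=\int w(x,y)|\nabla u(y)|^2dy .$$
The function $u$ and its derivatives of order at most two are bounded by a fixed power of $1/\delta$. So, if $N$ is large, the region $\chi>\delta^{-1/24}$ contributes $O(\delta^{44})$ to each of the integrals below. In the remaining region, $r=|y-x|\lesssim\delta^{5/8}$ and $|s|\lesssim\delta^{23/24}$. There
\begin{equation}\label{lamcomp}
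\tfrac12\tau\lambda(x)-C\eta\le\tau\lambda(y)\le2\tau\lambda(x)+C\eta .
\end{equation}

Let $Z=X_x+X_y$, acting on $M\times M$. We claim that for $i=1,2$
\begin{equation}\label{Zs}
|Z^i(y-x)|\lesssim\sqrt{\lambda(x)}\,r+|s|+r^2,\qquad|Z^is|\lesssim\sqrt{\lambda(x)}\,r+r^2 .
\end{equation}
Put $\nu_1=\nu$ and $\nu_2=H\bj\nu$, so that $\nu_2=X\nu$ on $M$. Then $Z^i(y-x)=\bj(\nu_i(y)-\nu_i(x))$. The vector $y-x$ is the sum of a horizontal vector, $sT(x)$ and $O(r^2)$. By \eqref{glaeser}, the horizontal derivatives of $\nu_i$ are $O(\sqrt\lambda)$. This proves the first estimate.

For the second, expand $Z^i\big((y-x)\cdot T(x)\big)$ by the Leibniz rule. The terms in which $T(x)$ is differentiated are $O(\sqrt\lambda\,r)$. The remaining term is $(\nu_i(y)-\nu_i(x))\cdot Y(x)$. Up to $O(r^2)$, it equals
$$H(y-x)\cdot Y\quad(i=1),\qquad\rho'''(y-x,X,Y)+H\bj H(y-x)\cdot Y\quad(i=2).$$
Both expressions are $O(\sqrt\lambda\,r)$ by \eqref{glaeser}. This proves \eqref{Zs}. The same estimates hold for $Z=Y_x+Y_y$.

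The weight $w$ is a function of $s/(\kappa\delta)$ and $(y-x)/\delta^{2/3}$, and the first two derivatives of this function are $O(w)$. So \eqref{Zs} gives, in the region $\chi\le\delta^{-1/24}$,
\begin{equation}\label{Zw}
|Zw|\lesssim\eta\,\omega^{1/2}w,\qquad|Z^2w|\lesssim\eta\,\omega\,w .
\end{equation}
Integrating by parts in $y$, we get
\begin{align*}
X\Theta&=\int wX|u|^2+\int(Zw)|u|^2,\\
X^2\Theta&=\int wX^2|u|^2+2\int(Zw)X|u|^2+\int(Z^2w)|u|^2,
\end{align*}
and similarly for $Y$. By \eqref{box},
$$\tfrac12\Delta_0|u|^2=|\nabla u|^2-\Re\bar u\,\Box u+\lambda\Re\bar u\,Du+O(\sqrt\lambda\,|u||\nabla u|).$$

If $\kappa$ is large, Lemma \ref{garding} applies to $w(x,\cdot)$, uniformly in $x$. Together with \eqref{lamcomp} and \eqref{Zw}, it yields, for some $\gamma>0$,
\begin{align*}
\tfrac12\Delta_0\Theta&\ge(1-C\eta)\mathcal I+2\gamma\tau\lambda\Theta-C\eta\Theta-U\big([\Box u]+C\delta^{20}\big),\\
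\frac{|\nabla\Theta|^2}{4\Theta}&\le(1+\eta)\mathcal I+C\eta\,\omega\,\Theta .
\end{align*}
Let $V=U^{1+\eps}$, where $\eps=C'\eta$ and $C'$ is large. Then
$$\Delta_0V=(1+\eps)\,U^{\eps-1}\Big(\tfrac12\Delta_0\Theta-(1-\eps)\frac{|\nabla\Theta|^2}{4\Theta}\Big).$$
The terms containing $\mathcal I$ have a nonnegative sum. Hence, for a suitable $C_0$,
$$(\cL_k-C_0\eta)V\le CU^\eps\big([\Box u]+\delta^{20}\big).$$
Since $|\log U|\lesssim\log(1/\delta)$, we have $U^\eps\approx1$. Applying the positive operator $G_k$ proves the lemma.\qed

\subsection{Proof of Lemma \ref{planar}}
After subtracting an affine function, we may assume $\varphi\ge0=\varphi(0)$. We may also assume $m=m(0,a)>0$. If $\mu$ denotes the circular mean of $\varphi$, then
$$m=2\pi a\mu'(a)\le2\pi\mu(2a).$$
Let $2ae$, with $|e|=1$, be a maximum point of $\varphi$ on $|\zeta|\le2a$. There the gradient of $\varphi$ points in the direction $e$ and has length at least $m/(4\pi a)$. By convexity,
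$$(\zeta\cdot e-2a)_+\le4\pi a\,\varphi(\zeta)/m\qquad(\zeta\in\C).$$

Let $\sigma$ be the minimum of $t$ and the first time at which $\Gamma^\flat$ reaches $Km$. It\^o's formula gives $\mathbb E\varphi(\zeta_\sigma)=\mathbb E\Gamma^\flat_\sigma\le Km$. The martingale $y_s=\zeta_s\cdot e$ has mean zero, so
$$\mathbb E|y_\sigma|=2\,\mathbb E(y_\sigma)_+\lesssim Ka .$$
Let $\sigma'$ be the first time at which $|y_s|=\sqrt t$. Doob's inequality gives $\mathbb P(\sigma'\le\sigma)\le\mathbb E|y_\sigma|/\sqrt t$. Moreover,
$$2\,\mathbb E(\sigma\wedge\sigma')=\mathbb E\,y^2_{\sigma\wedge\sigma'}\le\sqrt t\,\mathbb E|y_\sigma| .$$
Therefore $\mathbb P(\sigma=t)\lesssim Ka/\sqrt t$, which proves \eqref{pl1}.

For \eqref{pl2}, discard the contribution of $[0,t/2]$ to $\Gamma_t^\flat$, and reverse time on $[t/2,t]$. The density of $\zeta_{t/2}$ is at most $C/t$. So the probability in \eqref{pl2} is at most
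$$\frac Ct\int_{|\zeta|\le K\sqrt t}\mathbb P_\zeta\big(\Gamma^\flat_{t/2}<Km(\zeta,a)\big)\,dA(\zeta),$$
where $\mathbb P_\zeta$ refers to Brownian motion started at $\zeta$. Now apply \eqref{pl1}.\qed

\subsection{Proof of Lemma \ref{maxlem}}
Let $f\ge0$, and put $s_i=\theta4^{-i}/\Lambda^2$ for $i\in\mathbb Z$. Define
$$f_j=\sup_{i\le j}P_{s_i}f,\qquad f^*=\sup_jf_j .$$
For an integer $n\ge1$ we have $P_{s_j}f\le f_{j-n}+b_j$, where $b_j=f_j-f_{j-n}\ge0$ and $\sum_jb_j\le nf^*$. By Schur's test, $R_j$ has norm at most $\beta$ on $L^q$. Hence
$$\big\|\sup_jR_jb_j\big\|_q\le\beta\Big(\sum_j\|b_j\|_q^q\Big)^{1/q}\le\beta n\|f^*\|_q .$$
Next, $R_jf_{j-n}\le\beta f^*+\mathcal Df$, where
$$\mathcal Df(x)=\sup_j\int\sup_{i\le j-n}|P_{s_i}f(y)-P_{s_i}f(x)|\,P_{t_j'}(x,dy).$$
The operator $\mathcal D$ is sublinear. By Stein's maximal theorem, it is bounded on every $L^q$, $q>1$, uniformly in $n$ and $\Lambda$.

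On $L^2$ we replace both suprema by sums of squares and use
$$\iint|h(y)-h(x)|^2P_t(x,dy)\,dx=2\la(I-P_t)h,h\ra\le2t\|\nabla h\|_2^2 .$$
With the spectral theorem, this gives
$$\|\mathcal Df\|_2^2\le2\sum_i\sum_{j\ge i+n}t_j\|\nabla P_{s_i}f\|_2^2\lesssim4^{-n}\Lambda^2\sum_is_i\|\nabla P_{s_i}f\|_2^2\lesssim4^{-n}\Lambda^2\|f\|_2^2 .$$
By the Marcinkiewicz interpolation theorem, $\mathcal D$ has norm $O((2^{-n}\Lambda)^{c_q})$ on $L^q$ for some $c_q>0$. Choosing $n\approx C_q\log\Lambda$ makes this $O(1/\Lambda)$, and the lemma follows.\qed

\end{document}
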